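\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate,hyperref}

\def \R {\mathbb{R}}
\def \V {\mathcal{V}}
\def \W {\mathcal{W}}
\def \N {\mathcal{N}}
\def \OO {\mathcal{O}}
\def \HH {\mathcal{H}}
\def \TT {\mathcal{T}}
\def \sE {\mathsf{E}}
\def \sX {\mathsf{X}}
\def \sY {\mathsf{Y}}
\def \ff {\mathfrak{f}}
\def \e {\varepsilon}
\def \bg {\overline{g}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\title{On ancient Ricci flows with non-unique tangent flows at infinity}
\author{Claude}
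\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In this paper, we show that Bamler's tangent flow at infinity may depend on the sequence of scaling factors. We construct (1) an ancient Ricci flow on a closed simply connected $12$-manifold, and (2) an ancient Ricci flow with bounded Nash entropy on a closed $11$-orbifold, each of which has uncountably many non-isometric tangent flows at infinity. The tangent flows are generated by compact Einstein spaces with two conical points, and both flows are of Type I up to a logarithmic factor.
\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By Bamler's compactness theory \cite{Bam20b,Bam20c}, every sequence of parabolic blow-downs of an ancient Ricci flow on a closed manifold subconverges to a metric flow, called a \emph{tangent flow at infinity}. A basic question is whether this limit is unique.

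For real-analytic equations, such questions are usually attacked with a \L ojasiewicz inequality. In this way Simon \cite{S83} proved the uniqueness of tangent cones with smooth cross section for minimal submanifolds, and Colding-Minicozzi \cite{CM14} did the same for Ricci flat manifolds with Euclidean volume growth. For the Ricci flow, Chan-Ma-Zhang \cite{CMZ24} used the inequality of Sun-Wang \cite{SW15} to prove that a closed and smooth tangent flow is unique, both at a singular time and, when the Nash entropy is bounded, at infinity; see \cite{Li26a} for finer asymptotics. At a singular time, uniqueness is now also known for round cylinders \cite{CM21,FL25}, for cylinders over arbitrary positive Einstein manifolds \cite{Li26b}, and for asymptotically conical shrinkers \cite{LYZ26}.

The classical examples of non-uniqueness all exploit some freedom in the data. Those of White \cite{W92} and Topping \cite{To97} use target metrics which are not analytic, those of Colding-Naber \cite{CN13} satisfy only the inequality $\Ric\geq0$, and the collapsed Ricci flat manifolds of Hattori \cite{Ha17} have infinite topological type. No such freedom is available for a Ricci flow on a closed manifold.

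Chan-Ma-Zhang also proved that the tangent flows at infinity never depend on the base point, and they left open whether they depend on the scaling factors. Our first result is that they can. Let $X=\mathbb{CP}^2\#6\overline{\mathbb{CP}}{}^2$.

\begin{Theorem}[Non-uniqueness on a closed manifold]\label{Thm_main}
There is an ancient Ricci flow on $S^3\times S^3\times S^2\times X$ which has uncountably many pairwise non-isometric tangent flows at infinity.
\end{Theorem}

This flow collapses along a circle action as $t\to-\infty$. The collapse serves only to remove an orbifold locus, and it is not the cause of the non-uniqueness. Let $S^2(p,q)$ be the $2$-sphere with two orbifold points of coprime orders $p$ and $q$.

\begin{Theorem}[Non-uniqueness with bounded entropy]\label{Thm_main_1}
For suitable $p$ and $q$, there is an ancient Ricci flow with bounded Nash entropy on the closed orbifold $S^3\times S^2(p,q)\times S^2\times X$ which has uncountably many pairwise non-isometric tangent flows at infinity.
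\end{Theorem}

The two flows admit the following description.

\begin{Theorem}\label{Thm_description}
There is a nontrivial family of Einstein metrics $g_\theta$, with $\theta$ in an interval, on the orbifold $M=S^2(p,q)\times S^2\times X$ with the following property. Let $Y_\theta$ be the sine-cone over $S^2\times(M,g_\theta)$, equipped with its normalized volume measure. For either of the above flows and for every $\theta$, there is a tangent flow at infinity whose slice at almost every time $t<0$ is $Y_\theta$ with distances multiplied by $\sqrt{20|t|}$. Moreover, both flows satisfy
$$\operatorname{diam}(g_t)\leq C\sqrt{|t|},\qquad |{\Rm_{g_t}}|\leq C\,\frac{(\log|t|)^{1/5}}{|t|}\qquad\text{for all }\ t\ll-1.$$
\end{Theorem}

We do not obtain one example which both lives on a manifold and has bounded entropy. The orbifold points enter because we need a very unstable positive Einstein $4$-space whose spectrum avoids finitely many values, and we can verify this only for an explicit family of orbifolds. The Einstein manifolds of Li-Sun \cite{LS26} are natural candidates for a replacement. Our construction says nothing about finite-time singularities.

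Let us describe the mechanism. We resolve the two vertices of $Y_\theta$ by a Ricci flat bubble of size $\e$. The bubble is one of B\"ohm's metrics \cite{Bo99}, found in closed form by Dancer-Wang \cite{DW99}, and it approaches its asymptotic cone unusually fast. Left alone, it grows under the normalized flow, much as in the work of Deruelle-Ozuch \cite{DO24}. However, the cone has complex indicial roots, so eigenvalues of the linearized operator cross zero periodically in $\log\e$. This is the oscillation behind the infinite families of Einstein metrics and harmonic maps in \cite{Bo98,BC97}; see also \cite{GHP03}. At such a value of $\e$, a zero mode of the right amplitude stops the growth of the bubble. We call this state a \emph{stall}. During a stall, the zero mode pushes $\theta$ very slowly in the direction which makes that mode more unstable, and we can follow this motion for a distance of order $1/|\log\e|$. Our flow passes through infinitely many stalls, spaced boundedly in $\log\e$. Since the harmonic series diverges, $\theta$ travels an infinite distance. Two modes which push in opposite directions then make $\theta$ oscillate as $t\to-\infty$.

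The rest of the paper is arranged as follows. Section 2 collects some standard facts, and Section 3 constructs $(M,g_\theta)$. In Section 4 we glue in the bubble and study the non-oscillating modes. Section 5 treats the oscillating modes. In Section 6 we build an approximate solution, in Section 7 we invert its linearization, and in Section 8 we prove the three theorems. The orbits connecting two stalls are constructed in the appendix.

\section{Preliminaries}

\subsection{Tangent flows at infinity}

We shall work with the normalized flow
\begin{equation}\label{NRF}
\partial_sg=-2\Ric_g+20g.
\end{equation}
If $g(s)$ solves (\ref{NRF}), then $g_t=20|t|\,g(-\frac1{20}\log|t|)$ is a Ricci flow. We refer to \cite{Bam20b} for metric flows and $\mathbb{F}$-convergence. The heat kernel estimates which make a Ricci flow an $H$-concentrated metric flow rest on the maximum principle, so they also hold on closed orbifolds.

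\begin{Lemma}\label{slices}
Let $g(s)$ be an ancient solution of (\ref{NRF}), equipped with a conjugate heat kernel measure, and let $s_j\to-\infty$. Assume that for every $s$ the slices at time $s_j+s$ converge in the measured Gromov-Hausdorff sense to a fixed space $Y$ with a measure of full support. Then there is a tangent flow at infinity whose slice at almost every $t<0$ is $Y$ with distances multiplied by $\sqrt{20|t|}$.
\end{Lemma}

\begin{proof}
By \cite[Section 7]{Bam20b}, the corresponding blow-downs $\mathbb{F}$-converge along a subsequence. By the definition of the $\mathbb{F}$-distance, along a further subsequence almost every time slice converges in the Gromov-$W_1$ sense.
\end{proof}

\subsection{The Einstein operator}

Let $\Delta_L$ be the Lichnerowicz Laplacian and let $B(h)=\dv h-\frac12d\tr h$, so that the linearization of $-2\Ric$ is $\Delta_Lh-\mathcal{L}_{B(h)}g$. If $\Ric=\Lambda g$, we write $\Delta_E=-\Delta_L-2\Lambda=\nabla^*\nabla-2\Rm$. A tensor is \emph{TT} if its trace and divergence vanish. We shall use the following facts about closed Einstein spaces with $\Lambda>0$; see \cite[Chapter 12]{Be87}.

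The operator $\Delta_L$ commutes with the trace, the divergence, and their adjoints. Hence the eigenvalues of $\Delta_E$ on the complement of the TT tensors have the form $\lambda-2\Lambda$, where $\lambda$ is an eigenvalue of the Hodge Laplacian on functions or $1$-forms. On coclosed $1$-forms $\lambda\geq2\Lambda$, with equality only for Killing fields. On a product, the eigenvalues of $\Delta_L$ are sums of eigenvalues on the factors.

On a K\"ahler-Einstein surface without holomorphic vector fields, the nonzero eigenvalues on functions exceed $2\Lambda$. On anti-Hermitian tensors $\Delta_E\geq0$, with kernel $H^1(X,TX)$. On traceless Hermitian tensors, $-\Delta_L$ is the Hodge Laplacian on anti-self-dual $2$-forms, whose nonzero eigenvalues are eigenvalues on $1$-forms.

\section{Construction of the link}

In this section all Einstein constants are equal to $9$.

\subsection{A very unstable Einstein orbifold}

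For $0<m<\frac19$, let $r_1<r_2$ be the positive zeros of $V=1-2m/r-3r^2$. Let $\Sigma_m$ be the Schwarzschild-de Sitter space
$$V^{-1}dr^2+Vd\tau^2+r^2g_{S^2(1)},\qquad r_1\leq r\leq r_2.$$
The ratio of its two cone angles is $t(2+t)/(2t+1)$, where $t=r_1/r_2$, and it has positive derivative in $m$. Thus, for a dense set of $m$, the period of $\tau$ can be chosen so that $\Sigma_m$ is an orbifold $S^2(p,q)\times S^2$. We consider only $O(2)\times O(3)$-invariant tensors on $\Sigma_m$. The operators on these tensors do not involve the period of $\tau$, and they depend analytically on $m$.

\begin{Lemma}\label{sigma}
The nonzero eigenvalues of the Laplacian on invariant functions exceed $18$. On invariant TT tensors, $\Delta_E$ has exactly one nonpositive eigenvalue. It is simple, and it tends to $-\infty$ as $m\to0$.
\end{Lemma}

\begin{proof}
If $\Delta f=-\lambda f$, then $w=f'(r)$ satisfies $(r^2V^2w')'+r^2V(\lambda-18-2V/r^2)w=0$. Multiplying by $w$ and integrating, we get $\lambda>18$ unless $w=0$. Invariant $1$-forms are exact, so $\Delta_E>0$ on the complement of the TT tensors and the metric.

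Let $h$ be an invariant TT tensor with $\Delta_Eh=0$. By the linearized Birkhoff theorem, $h$ is the sum of a Lie derivative and the variation produced by changing $m$ and the period of $\tau$. Since $h$ is regular at both ends, both cone angles are stationary. This forces first $m$ and then the period to be stationary. Hence $h$ is a Lie derivative, and $h=0$. The number of negative eigenvalues of $\Delta_E$ is therefore independent of $m$.

As $m\to\frac19$, after rescaling the coordinates $r$ and $\tau$, the metric converges smoothly to the product $g_1+g_2$ on $S^2\times S^2$. There the nonpositive eigenvalues on invariant tensors are $-18,-18,0,0$, belonging to $g_1,g_2,fg_1,fg_2$, where $f$ is the first invariant eigenfunction. For $m<\frac19$ the last two eigenvalues become the positive eigenvalue of $fg$ and $\nabla^2f$. So there are two negative eigenvalues, and one of them belongs to $g$.

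As $m\to0$, the metric rescaled by $(2m)^{-2}$ converges near $r_1$ to the Schwarzschild metric, with $V=1-1/r$. Let $h$ be $r^{-2}$ times the difference of the $(r,\tau)$ part and the spherical part of this metric. Then
$$\int_1^\infty\big(|\nabla h|^2-2\ip{\Rm h}{h}\big)r^2dr=4\int_1^\infty(8Vr^{-4}-4r^{-5})\,dr=-\tfrac43.$$
This is the instability found in \cite{GPY82}. A cutoff of $h$ shows that the lowest eigenvalue on $\Sigma_m$ is at most $-cm^{-2}$.
\end{proof}

We denote this eigenvalue by $-\frac{81}4-\Omega$ and its eigentensor by $\psi$.

\subsection{Cubic surfaces}

For $\mu\in(1,\infty)$ consider the smooth cubic surface
$$X_\mu=\{z_0^3=z_1^3+z_2^3+z_3^3-3\mu z_1z_2z_3\}\subset\mathbb{CP}^3.$$
Its K\"ahler-Einstein metric \cite{Ti90} is unique and depends analytically on $\mu$. It is invariant under complex conjugation $\iota$ and under the group $\mathbb{Z}_3$ acting on $z_0$. We consider only $\mathbb{Z}_3$-invariant tensors on $X_\mu$, and call them \emph{even} or \emph{odd} according to the action of $\iota$.

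Since $X_\mu/\mathbb{Z}_3=\mathbb{CP}^2$, there is no invariant anti-self-dual harmonic form. The space $H^1(X_\mu,TX_\mu)$ is the cubic part of the Jacobian ring. Its invariant part is spanned over $\mathbb{C}$ by $z_1z_2z_3$, the direction of our family. We identify the $X_\mu$ by equivariant diffeomorphisms so that the derivative $\beta$ of the metric is TT. Then the volume form is constant. By Section 2.2, $\Delta_E$ is positive on the complement of the metric, the even tensor $\beta$, and one odd tensor in its kernel. Let $\theta$ be a parameter for which $\beta$ has unit mean square, and let $\lambda_l(\theta)$ be the analytic branches of eigenvalues on invariant functions.

\begin{Lemma}\label{cubic}
There are two branches, which we label $\lambda_1$ and $\lambda_2$, such that $\lambda_1'\lambda_2'<0$ somewhere. No branch is identically equal to $25-3\sqrt5$.
\end{Lemma}

\begin{proof}
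We first show that the area of the real locus $\operatorname{Fix}(\iota)$ is not constant. After rescaling $z_0$, the limits of $X_\mu$ as $\mu\to\infty$ and $\mu\to1$ are the two real forms $z_0^3=z_1z_2z_3$ and $z_0^3=(z_1^2+z_2^2)z_3$ of the polystable cubic $\mathbb{CP}^2/\mathbb{Z}_3$.

Odaka-Spotti-Sun \cite{OSS16} proved that the Gromov-Hausdorff compactification of the space of K\"ahler-Einstein cubic surfaces is the GIT quotient, the convergence being realized in $\mathbb{CP}^3$ by orthonormal bases of anticanonical sections. So at both ends our metrics converge to the quotient of the Fubini-Study metric, smoothly away from the singular points. The bases can be chosen real, and the space of closed orbits of a real reductive group is Hausdorff \cite{RS90}. Hence $\iota$ converges to the real structure of the corresponding real form.

No area is lost at the singular points. Indeed, the set where the regularity scale is at most $r$ has volume $O(r^4)$ \cite{CN15}. A ball whose radius is a small multiple of the regularity scale meets $\operatorname{Fix}(\iota)$ in at most one totally geodesic disk. So the area of $\operatorname{Fix}(\iota)$ in that set is $O(r^2)$.

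Under the quotient map $[a:b:c]\mapsto[abc:a^3:b^3:c^3]$, the first real locus is the injective image of $\mathbb{RP}^2$. The second is covered three times by the isometric copy $\{[a:\bar a:c]\,|\,c\in\R\}$ of $\mathbb{RP}^2$. The two limit areas therefore differ.

Fix $\theta$ at which the area has nonzero derivative. We use the equivariant heat trace expansion \cite{Do76}, which may be differentiated in $\theta$. The coefficients of $t^{-2}$ and $t^{-1}$ in $\sum e^{-t\lambda_l}$ are determined by the volume, the total scalar curvature, and the area of the complex curve $\{z_0=0\}$. All of these are constant, so $\sum\lambda_l'e^{-t\lambda_l}=O(t^{-1})$ as $t\to0$. On the other hand, insert the parities as signs. The three involutions in $\iota\,\mathbb{Z}_3$ are conjugate, so the leading term of $\sum\pm e^{-t\lambda_l}$ is $\operatorname{Area}(\operatorname{Fix}(\iota))/16\pi t$. Hence $|\sum\pm\lambda_l'e^{-t\lambda_l}|\geq ct^{-2}$, and the numbers $\lambda_l'$ take both signs.

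Finally, by spectral convergence \cite{CC00}, a constant branch is an eigenvalue $6j(j+2)$ of $\mathbb{CP}^2$, which is an integer.
\end{proof}

\subsection{The choice of the link}

Let $(M,g_\theta)=\Sigma_m\times X_\theta$ and let $g_S$ be the round metric of radius $\frac13$ on $S^2$. The product $\psi_l$ of $\psi$ with the $l$-th eigenfunction of $X_\theta$ is a TT eigentensor on $M$, with eigenvalue $\nu_l=-\frac{81}4-\Omega+\lambda_l$. We normalize it to have unit mean square. We call $l$ an \emph{oscillating mode} if $\lambda_l<\Omega$, and then $\omega_l=\sqrt{\Omega-\lambda_l}$ is its \emph{frequency}. There are finitely many such modes.

Let $\omega_*$ be a large absolute constant, to be fixed in Propositions \ref{transition} and \ref{linear}.

\begin{Lemma}\label{choice}
There are an orbifold $\Sigma_m$ and a compact interval $I$ such that the following hold on $I$.
\begin{enumerate}[(1)]
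\item No $\nu_l$ belongs to $\{0,-8,-14,-18,-20,-\frac{81}4\}$, and $25-3\sqrt5$ is not an eigenvalue on invariant functions on $M$.
\item $\omega_1,\omega_2\geq\omega_*$, \ $|\omega_1/\omega_2-1|\leq1/\omega_*$, \ and \ $\omega_1'\omega_2'<0$.
\item For $i=1,2$ and each oscillating mode $l$, either $\omega_l\equiv\omega_i$, or $\omega_l/\omega_i$ has nonvanishing derivative and is irrational at the midpoint of $I$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Lemma \ref{cubic}, choose $\theta$ such that $\lambda_1'\lambda_2'<0$ and no $\lambda_l$ equals $25-3\sqrt5$. The eigenvalues on invariant functions on $\Sigma_m$ tend to integers as $m\to\frac19$, and $\Omega$ is a nonconstant analytic function of $m$. So (1) holds outside a discrete set of $m$, and (2) holds for small $m$. If $\lambda_l\not\equiv\lambda_i$, then $(\Omega-\lambda_l)/(\Omega-\lambda_i)$ is constant in $\theta$ for at most one $\Omega$. After fixing $m$, we move $\theta$ slightly to obtain (3), and let $I$ be a small interval around it.
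\end{proof}

The modes with the same frequency function and the same parity as the mode $i\in\{1,2\}$ form the \emph{multiplet} of $i$.

\section{Resolution of the sine-cone}

Let $\OO=S^3\times M$, where $S^3$ has polar coordinates $(0,\pi)\times S^2$. From now on all tensors on $\OO$ are invariant under $O(3)$, under the groups of Section 3, and under the reflection $r\mapsto\pi-r$ composed with $\iota$. We use the analogous convention, without the reflection, on $\R^3\times M$.

Consider a metric $dx^2+F(x)^2g_S+H(x)^2g_\theta$. The symmetric $2$-tensors split orthogonally into three subspaces preserved by $\Delta_L$:
\begin{itemize}
\item the space $\V_0$ of tensors $A_0(x)dx^2+A_1(x)F^2g_S+A_2(x)H^2g_\theta$;
\item the space $\W$ of sums $\sum w_l(x)H^2\psi_l$ over the oscillating modes;
\item the orthogonal complement $\V_1$, which contains $\Theta=H^2\beta$.
\end{itemize}
We write $\|h\|_{\sE}=\|\nabla h\|+\|h/H\|$, where $\|\cdot\|$ is the $L^2$ norm. In integrals, the volume of $S^2\times M$ is normalized to be $1$.

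\subsection{The bubble}

On $\R^3\times M$ consider the metric of B\"ohm and Dancer-Wang,
\begin{equation}\label{bubble}
g_B=\frac{dH^2}{1-H^{-6}}+H^2(1-H^{-6})g_S+H^2g_\theta,\qquad H\geq1.
\end{equation}
In terms of the arclength $x$, we have $H'=F/H$ and $F'=1+2H^{-6}$. It follows that $g_B$ is smooth at $x=0$, and that
$$\Delta\log F=9F^{-2},\qquad\Delta\log H=9H^{-2},\qquad 2F''/F+8H''/H=0.$$
These are the Ricci flat equations.

Let $\mathcal{A}=F^2H^8$, and let $\mathsf{m}=\mathcal{A}'/\mathcal{A}$ be the mean curvature of the level sets of $x$. Put
$$\Gamma=\frac{10\mathcal{A}}{11\mathsf{m}}-\int_0^x\mathcal{A},\qquad D=\frac{11}{\mathcal{A}}\Big(\int_0^x\mathcal{A}\Big)\partial_x,\qquad Z_B=2g_B-\mathcal{L}_Dg_B.$$
Since $D$ is a gradient field of divergence $11$, the tensor $Z_B$ is TT, and $\Delta_LZ_B=0$. It is the derivative of $g_B$ under scaling, and $|Z_B|=O(H^{-6})$. The Riccati equation gives $\Gamma'=\frac{10}{11}\mathcal{A}\,|\mathring{\rm II}|^2/\mathsf{m}^2$, which is positive and $O(x^{-2})$. So $\Gamma$ increases from $0$ to a finite limit $\Gamma_\infty$; this is the renormalized volume argument of \cite{BH23}. Moreover,
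\begin{equation}\label{Zxx}
Z_B(\partial_x,\partial_x)=-22\,\Gamma\,\mathsf{m}/\mathcal{A}<0,
\end{equation}
and the limit of this expression at $x=0$ is $-\frac{16}3$.

\begin{Lemma}\label{stability}
Let $q(h)=-\ip{\Delta_Lh}{h}$ on the bubble.
\begin{enumerate}[(1)]
\item On $\V_0$ we have $q\geq0$, and every solution of $\Delta_Lh=0$ which decays at infinity is a multiple of $Z_B$.
\item On $\V_1$ we have $q(h)\geq c\|h\|_{\sE}^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $h\in\V_0$ be a decaying solution of $\Delta_Lh=\lambda h$ with $\lambda\geq0$. By the maximum principle, $h$ is TT. Since $F'/F>H'/H$, the TT conditions express $A_1$ and $A_2$ in terms of $A_0$ and $A_0'$. Thus $A_0$ solves a scalar equation. By (\ref{Zxx}), the ratio $R=A_0/Z_B(\partial_x,\partial_x)$ is smooth and even, and it satisfies $R''+bR'=\lambda R$, where $b=4/x+O(x)$ near $0$. If $\lambda=0$, then $R$ is constant. If $\lambda>0$, then $|R|$ is nondecreasing while $h$ decays exponentially, so $h=0$. The essential spectrum of $-\Delta_L$ is $[0,\infty)$, and hence $q\geq0$.

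(2) The function $H^{-9/2}$ satisfies $-\Delta H^{-9/2}\geq\frac{81}4H^{-13/2}$, because $H'\leq1$. Therefore
\begin{equation}\label{hardy}
\|\partial_x\varphi\|^2\geq\tfrac{81}4\|\varphi/H\|^2.
\end{equation}
Write $h=h^0+dx\otimes\xi+\xi\otimes dx+h^2$. Here $h^0$ has the form of an element of $\V_0$, but with coefficients that depend on the point of $M$ and have mean zero; $\xi$ is a $1$-form along $M$; and $h^2$ is traceless along $M$. Let $\kappa=H'/H$ and let $\nabla^M$ be the connection of $H^2g_\theta$. Expanding $|\nabla h|^2-2\ip{\Rm h}{h}$ and integrating by parts on $M$, we find
\begin{align*}
q(h)={}&q_0(h^0)+\int|\nabla^Mh^0|^2+\int\Big(|\partial_xh^2|^2+H^{-2}\ip{\Delta_E^{g_\theta}h^2}{h^2}\Big)\\
&+\int\Big(2|\partial_x\xi|^2+2|\nabla^M\xi|^2+\big(22\kappa^2+4(F'/F)^2-4H''/H\big)|\xi|^2\Big)\\
&+\int8\kappa\Big(\ip{\nabla^M(A_2-A_0)}{\xi}-\ip{h^2}{\nabla^M\xi}\Big).
\end{align*}
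Here $q_0\geq0$ is the form of part (1), applied at each point of $M$.

Since $|\nabla^M(A_2-A_0)|^2\leq\frac98|\nabla^Mh^0|^2$, the first cross term is at least $-\frac9{10}|\nabla^Mh^0|^2-20\kappa^2|\xi|^2$. The second involves only the non-TT part $\hat h$ of $h^2$, and it is at least $-2|\nabla^M\xi|^2-8H^{-2}|\hat h|^2$. On $\hat h$ we have $\Delta_E^{g_\theta}\geq-9$ by Bochner's formula, and $9+8<\frac{81}4$. On the TT part we have $\Delta_E^{g_\theta}\geq-\frac{81}4+c$ by the definition of $\V_1$. Also $(F'/F)^2-H''/H\geq H^{-2}$. Now (\ref{hardy}) and the Poincar\'e inequality on $M$ give $q(h)\geq c\|h/H\|^2$. Since $|{\Rm}|\leq CH^{-2}$, the lemma follows.
\end{proof}

\subsection{The approximate Einstein metrics}

Let $\e=e^u$ be small, and write $\e^2g_B=dx^2+F^2g_S+H^2g_\theta$, so that now $H\geq\e$ and $F^2=H^2(1-\eta)$, where $\eta=(\e/H)^6$. Setting $F=\sin r$, we define a smooth metric on $\OO$ by
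\begin{equation}\label{ansatz}
\bg_{u,\theta}=\frac{dx^2}{1-F^2}+F^2g_S+H^2g_\theta=\frac{dr^2}{(1+2\eta)^2}+\sin^2r\,g_S+H^2g_\theta.
\end{equation}
As $\e\to0$ it converges to the sine-cone $Y_\theta$, whose metric $dr^2+\sin^2r\,(g_S+g_\theta)$ has Einstein constant $10$. It has bounded geometry at scale $H$ in uniformizing charts. Pointwise bounds written with $O(\cdot)$ will also hold after applying powers of $H\nabla$, $\partial_u$, and $\partial_\theta$.

We identify the spaces $(\OO,\bg_{u,\theta})$ for different $u$ by the radial diffeomorphisms which make their volume forms proportional. We integrate over the half $r\leq\frac\pi2$ with respect to the common measure of total mass $\int_0^{\pi/2}\sin^{10}r\,dr$. Put
$$E_0=-2\Ric_{\bg}+20\bg,\qquad Z=\partial_u\bg,\qquad L=\Delta_L+20.$$
Note that $\partial_\theta\bg=\Theta$. We identify tensors for different $(u,\theta)$ by $L^2$ isometries which preserve $\V_0$, $\V_1$, $\Theta$, and each oscillating $H^2\psi_l$. These are obtained from the obvious bundle isometries by a finite rank correction on $M$.

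\begin{Lemma}\label{errors}
We have $E_0,Z,LZ,L\Theta=O(\eta)$ and $\tr Z=O(\e^6)$. There are absolute constants $z_0,c_0>0$ such that
$$\|Z\|^2=z_0\e^{11}(1+O(\e)),\qquad\ip{E_0}{Z}=c_0z_0\e^{11}(1+O(\e)).$$
\end{Lemma}

\begin{proof}
The Ricci eigenvalues of $\bg$ along $\partial_r$, $S^2$, and $M$ are
$$2F'^2+8(1-\eta)F',\qquad9+F'^2,\qquad(1-\eta)(9+F'),$$
where $F'=1+2\eta$. Hence $E_0=O(\eta)$. The same bound holds for $L\Theta$, which equals $2(10-(1-\eta)(9+F'))\Theta$. The relative difference between $\bg$ and $\e^2g_B$ is $O(H^2)$, and the total volume varies by $O(\e^6)$. So $Z=Z_B+O(H^2\eta)$ in orthonormal frames. This gives all the assertions except the sign of $c_0$.

The Ricci eigenvalues above are exactly the first variation of the Ricci tensor of the bubble in the direction $k=F^2dx^2$. Since $Z_B$ is TT and $\Delta_LZ_B=0$, integration by parts and (\ref{Zxx}) give, with $\zeta=Z_B(\partial_x,\partial_x)$,
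$$c_0z_0=\int\ip{\Delta_Lk-\mathcal{L}_{B(k)}g_B}{Z_B}=\lim_{x\to\infty}\mathcal{A}F^2(-\zeta'-2\mathsf{m}\zeta)=1980\,\Gamma_\infty>0.\qedhere$$
\end{proof}

\subsection{The non-oscillating modes}

The next lemma is in the spirit of Kr\"oncke's computation of the spectra of sine-cones \cite{Kr21}.

\begin{Lemma}\label{kernel}
On $Y_\theta$, every $h\in\V_0\oplus\V_1$ with $\|h\|_{\sE}<\infty$ and $Lh=0$ is a multiple of $\Theta$.
\end{Lemma}

\begin{proof}
On an $11$-dimensional cone, an $L^2$ eigensection of $\nabla^*\nabla$ has finite energy near the vertex, so we may integrate by parts below. The eigenvalues on functions on $Y_\theta$ are $(d+j)(d+j+10)$, where $j\geq0$ is an integer and $d(d+9)$, $d\geq0$, is an eigenvalue on the link. The nonzero eigenvalues on the link exceed $18$. So the value $20$ would require $j=0$ and $d(d+9)=25-3\sqrt5$, which Lemma \ref{choice} excludes. Hence $\tr h=0$ and $\dv\dv h=0$. Then $\dv h$ is a coclosed eigenform with eigenvalue $20$, and so a Killing field. Being a divergence, it vanishes.

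Let $z=\cos r$. Since $\nabla^2z=-zg$, the $1$-form $\alpha=h(\nabla z,\cdot)$ satisfies $\nabla^*\nabla\alpha=-\alpha$, so $\alpha=0$. Thus $h$ is tangent to the links and TT on each of them. On a TT mode of the link with eigenvalue $\nu>-\frac{81}4$, the eigenvalues of $-L$ are
$$(\gamma+j)(\gamma+j+10),\qquad\gamma=-\tfrac92+\sqrt{\tfrac{81}4+\nu},\qquad j=0,1,2,\dots$$
The eigenfunctions are $\sin^\gamma r$ times Gegenbauer polynomials in $\cos r$, of parity $(-1)^j$. A zero eigenvalue requires $\nu=0,-8,-14,-18,-20$, with $j=0,1,2,3,4$ respectively.

By Section 3, the TT modes of the link with $\nu\leq0$ are some of the $\psi_l$, two even parallel tensors with $\nu=-18$, and the even tensor $\beta$ and one odd tensor with $\nu=0$. Our symmetry forces $j$ to have the parity of the mode. In view of Lemma \ref{choice}, only $\beta$ remains.
\end{proof}

Let $Z_c$ be the product of $Z$ with a fixed cutoff function of $H/\e$. On $\V_0$ we define
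$$\mu(v)=\e^{-2}\frac{\ip{v}{Z_c}}{\ip{Z}{Z_c}},\qquad L_0v=Lv-\mu(v)Z.$$
Let $\V_1^\perp$ be the complement of $\Theta$ in $\V_1$, and let $L_1$ be $L$ followed by the projection onto $\V_1^\perp$.

\begin{Proposition}\label{nonoscillating}
The following hold for small $\e$.
\begin{enumerate}[(1)]
\item For $v\in\V_0\otimes\mathbb{C}$ and $\tau\in\R$, we have $\|v/H^2\|\leq C\|(i\tau-L_0)v\|$, where $C$ is an absolute constant.
\item There is a bounded symmetric operator $J$ on $\V_1^\perp$, independent of $u$ and bounded on $\sE$, such that $-\ip{Lv}{Jv}\geq c\|v\|_{\sE}^2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) The operator on $\V_0$ does not depend on $M$. Its indicial roots on the cone are $2,0,-3,-6,-9,-11$. The critical exponent for the norm $\|v/H^2\|$ is $-\frac72$, so the Mellin transform gives $\|v/H^2\|\leq C\|\Delta_Lv\|$ on the cone.

Suppose that the estimate fails for a sequence $\e\to0$ with bounded $\tau$. By the estimate on the cone and a cutoff argument, we obtain a nonzero limit with $v/H^2\in L^2$, either on $Y_\theta$ or on the bubble. On $Y_\theta$ it solves $Lv=i\tau v$, which contradicts symmetry and Lemma \ref{kernel}. On the bubble it solves $\Delta_Lv=\mu(v)Z_B$. Pairing with $Z_B$ gives $\mu(v)=0$, and then $v=0$ by Lemma \ref{stability}(1).

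For large $\tau$, let $f=(i\tau-L_0)v$ and write $v=v^\perp+\zeta Z$ with $v^\perp\perp Z$. We pair the equation with $v^\perp$ and with $Z$, and use $\|LZ\|\leq C\|Z\|$. This gives
$$|\tau|\,\|v^\perp\|+\big|(i\tau+\e^{-2})\zeta+\mu(v^\perp)\big|\,\|Z\|\leq C(\|f\|+\|v\|).$$
Since $|\mu(v^\perp)|\,\|Z\|\leq C\e^{-2}\|v^\perp\|$, we get $|\tau|\,\|v\|\leq C(\|f\|+\|v\|)$. So $\|L_0v\|\leq C\|f\|$ for large $\tau$, and the case $\tau=0$ applies.

(2) Lemma \ref{stability}(2) and a partition of unity give
\begin{equation}\label{garding}
-\ip{Lv}{v}\geq c\|v\|_{\sE}^2-C\|v\|^2\qquad\text{on }\V_1,
\end{equation}
both for $\bg$ and on $Y_\theta$. Thus $L_1$ has discrete spectrum on $Y_\theta$, and it has no kernel by Lemma \ref{kernel}. If $\Pi_+$ is the projection onto its finitely many positive eigenvectors, then $1-2\Pi_+$ has the required property on $Y_\theta$. We define $J$ in the same way, after approximating these eigenvectors in $\sE$ by tensors supported away from the vertices.

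Suppose that $\|v\|_{\sE}=1$ and $\limsup(-\ip{Lv}{Jv})\leq0$ along a sequence $\e\to0$. A subsequence converges weakly in $\sE$ and strongly in $L^2$. By (\ref{garding}) the limit is nonzero, and by lower semicontinuity it violates the inequality on $Y_\theta$.
\end{proof}

\section{The oscillating modes}

On the component $w=w_l$ of $\W$, with frequency $\omega$, the operator $L$ is
\begin{equation}\label{Lw}
Lw=\Delta w+\big(\tfrac{81}4+\omega^2\big)H^{-2}w+O(\eta)w,
\end{equation}
and $w$ has the parity of $\psi_l$ about $r=\frac\pi2$. Throughout, $k=|u|=|\log\e|$.

\subsection{Boundary values and phases}

On the sine-cone, let $j_\lambda$ be the solution of $Lj_\lambda=\lambda j_\lambda$ with the given parity, normalized at $r=\frac\pi2$. As $r\to0$,
$$j_\lambda=r^{-9/2}\big(E(\lambda)e^{i\varphi}r^{i\omega}+E^*(\lambda)e^{-i\varphi}r^{-i\omega}+O(r^2)\big).$$
Here $E^*(\lambda)=\overline{E(\bar\lambda)}$, and the real constant $\varphi$ is chosen so that $E(0)>0$. The equation is hypergeometric, and $E(\lambda)$ is a constant multiple of the product of the two factors $1/\Gamma\big(\frac12(j_0+\frac12-i\omega\pm\sqrt{25-\lambda})\big)$, where $j_0\in\{0,1\}$ is the parity. Hence $S=E/E^*$ is the Blaschke product
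\begin{equation}\label{blaschke}
S(\lambda)=\prod_{j\in j_0+2\mathbb{N}_0}\frac{1-\lambda/z_j}{1-\lambda/\bar z_j},\qquad z_j=25-\big(j+\tfrac12-i\omega\big)^2.
\end{equation}
We say that a real function asymptotic to $r^{-9/2}\re(Ae^{i\varphi}r^{i\omega})$ has \emph{boundary value} $A$.

On the bubble $\e^2g_B$, the equation $\Delta y+(\frac{81}4+\omega^2)H^{-2}y=0$ has a regular solution $y_u$. We normalize it so that
$$y_u=H^{-9/2}\big(\re(e^{-i\vartheta}e^{i\varphi}H^{i\omega})+O(\eta)\big).$$
By scaling, its \emph{phase} has the form
\begin{equation}\label{phase}
\vartheta_l(u,\theta)=\omega_l(\theta)u-\varphi_l(\theta),
\end{equation}
with $\varphi_l$ smooth.

\begin{Lemma}\label{oscillating}
For each oscillating mode, the following hold.
\begin{enumerate}[(1)]
\item There is a linear functional $a$ such that $\ip{(\partial_uL)w}{w}=-\omega^2a(w)^2+O(\e)(\|w\|+\|Lw\|)^2$.
\item $\|w\|_{\sE}^2\leq Ck^2\ip{(1+|L|)w}{w}$.
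\item If $\dist(\vartheta,\pi\mathbb{Z})\geq d>0$ and $\e$ is small, then $L$ has no eigenvalue in $[-cd,cd]$. If $\vartheta\in\pi\mathbb{Z}$, then $L$ has exactly one eigenvalue in $[-c,c]$, and it is $O(\e)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $y=y_u+O(H^{-5/2})$ be the regular solution of $Ly=0$ on $r\leq\frac\pi2$. Its $\sE$ norm on each dyadic shell is bounded, and its $L^2$ norm on $\{H\leq\delta\}$ is comparable to $\delta$ for $2\e\leq\delta\leq1$. There is a second solution, with unit Wronskian, which is $O(H^{-9/2})$ for $H\geq2\e$ and has a simple pole at $x=0$. Variation of constants gives $w=a(w)y+w_1$, where
$$\|w_1\|_{\sE(H\leq\delta)}\leq C\delta\|Lw\|,\qquad\text{and hence}\qquad|a(w)|\leq C(\delta^{-1}\|w\|+\delta\|Lw\|).$$
The coefficients of $\partial_uL$ have relative size $O(\eta)$. On the bubble, $\ip{(\partial_uL)y_u}{y_u}=-\ip{L\partial_uy_u}{y_u}$ is a Wronskian at infinity, and it equals $-\omega^2$. This proves (1).

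The same estimates give $\|w/H\|\leq C\sqrt k\,(\delta^{-1}\|w\|+\delta\|Lw\|)$. We apply this to the spectral pieces of $w$ on which $1+|L|$ is comparable to $\delta^{-2}$, for the $O(k)$ dyadic values $\delta\geq2\e$. On the remaining piece we use $H\geq\e$. Since $\|\nabla w\|^2\leq|\ip{Lw}{w}|+C\|w/H\|^2$, we obtain (2).

An eigenfunction with bounded eigenvalue $\lambda$ is a multiple of $y_u$ for $H\leq\sqrt\e$ and of $j_\lambda$ for $H\geq\sqrt\e$, up to relative errors $O(\e)$. Hence $S(\lambda)=e^{-2i\vartheta}+O(\e)$. By (\ref{blaschke}), $\arg S$ has positive derivative on $\R$, and $S(0)=1$. This locates the eigenvalues. Two orthogonal eigenfunctions cannot both be close to multiples of $j_0$. Finally, if $\vartheta\in\pi\mathbb{Z}$, joining $y_u$ to a multiple of $j_0$ gives an approximate zero mode.
\end{proof}

\subsection{The reduced system and its limit}

In Section 8 we shall see that the flow is governed to leading order by the \emph{reduced system}
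\begin{equation}\label{reduced}
(u,w)'=G(u,w,\theta):=\Big(c_0+\frac{e^{-11u}}{2z_0}\ip{(\partial_uL)w}{w},\ Lw\Big),
\end{equation}
together with the much slower equation
\begin{equation}\label{force}
\theta'=\frac{\ip{(\partial_\theta L)w}{w}}{2\|\Theta\|^2}.
\end{equation}
For fixed $\theta$, with only the modes $1$ and $2$ present, the formal limit of (\ref{reduced}) is the following \emph{limit system} for real functions $u,a_1,a_2$ of $s$:
\begin{equation}\label{limit}
A_i=a_ie^{-i\vartheta_i(u,\theta)},\qquad A_i=S_i(\partial_s)\overline{A_i},\qquad u'=c_0-\frac{e^{-11u}}{2z_0}\big(\omega_1^2a_1^2+\omega_2^2a_2^2\big).
\end{equation}
The middle equation is understood through the two-sided Laplace transform. A \emph{stall of type $i$} is a constant solution with $\vartheta_i\in\pi\mathbb{Z}$, with $a_i=\sqrt{2c_0z_0}\,\omega_i^{-1}\e^{11/2}$, and with the other amplitude equal to zero. Its value of $u$ is one of the numbers
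$$u_{i,j}(\theta)=(\varphi_i(\theta)-j\pi)/\omega_i(\theta),\qquad j\in\mathbb{Z}.$$

Fix a large integer $n_0$, which bounds the number of time derivatives used below.

\begin{Proposition}[Transitions]\label{transition}
If $\omega_*$ is large enough, then the following holds. Consider two stalls of different types at the same $\theta$, whose values $u_-$ and $u_+$ satisfy $10\leq\omega_1(u_+-u_-)\leq20$. Then (\ref{limit}) has a solution with $u'>0$ which converges exponentially in $C^{n_0}$ to these stalls as $s\to\mp\infty$. Moreover, the linearization of (\ref{limit}) at this solution, with any $f\in H^{n_0}(\R)$ added to the last equation, has a solution depending linearly on $f$ such that
$$\|\delta u\|_{H^{n_0}}+\e^{-11/2}\|\delta a_i\|_{H^{n_0}}\leq C\|f\|_{H^{n_0}}.$$
After the $a_i$ are divided by $\e^{11/2}$, all bounds are independent of the stalls.
\end{Proposition}

The proof is in the appendix. We next convert solutions of (\ref{limit}) into approximate solutions of (\ref{reduced}). The Laplace transforms of $A_i$ and $\overline{A_i}$ have the form $2E\hat c$ and $2E^*\hat c$. The inverse transform $w^{\rm out}$ of $\hat c(\lambda)j_\lambda$ solves $\partial_sw=Lw$ on the sine-cone, with boundary value $A_i$. Green's identity gives $|\im\lambda|\,\|j_\lambda\|^2\leq C(|E|^2+|E^*|^2)$. So on vertical lines the remainder in the expansion of $j_\lambda$ is bounded by $|E|+|E^*|$ times a fixed power of $1+|\lambda|$. Thus
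$$w^{\rm out}=r^{-9/2}\big(\re(A_ie^{i\varphi}r^{i\omega})+O(r^2)\big),$$
where the remainder is controlled by finitely many derivatives of $A_i$.

We \emph{splice} $a_iy_u$ to $w^{\rm out}$ with a cutoff function at $H\approx\sqrt\e$, where they agree up to a relative error $O(\e)$. The result $w$ satisfies
\begin{equation}\label{splice}
\|H(\partial_s-L)w\|=O(\e^{13/2}),\qquad\ip{(\partial_uL)w}{w}=-\omega_1^2a_1^2-\omega_2^2a_2^2+O(\e^{12}),
\end{equation}
and these bounds persist after applying $H\nabla$ and $\partial_s$. So $(u,w)$ solves (\ref{reduced}) with relative error $O(\e)$. The linearization of this procedure turns solutions of the linearized limit system into solutions of the linearized reduced system, again with relative error $O(\e)$.

\section{The approximate ancient solution}

We call a stall of type $i$ \emph{$d$-safe} if $\dist(\vartheta_l,\pi\mathbb{Z})\geq d$ for every oscillating mode $l$ outside the multiplet of $i$.

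If $\omega_l\equiv\omega_i$ and the parities differ, this condition holds for a fixed $d$, because the even and the odd solution $j_0$ are linearly independent. For the other modes, the phase at $u=u_{i,j}(\theta)$ is
$$\vartheta_l=(\omega_l/\omega_i)(\varphi_i-j\pi)-\varphi_l.$$
Lemma \ref{choice}(3) has two consequences.
\begin{enumerate}[(a)]
\item For fixed large $j$, the derivative $|\partial_\theta\vartheta_l|$ is comparable to $k$.
\item After shrinking $I$ about its midpoint, there are $d>0$ and $j_*$ such that, for every $\theta\in I$ and $i=1,2$, any $j_*$ consecutive stalls of type $i$ include a $3d$-safe one.
\end{enumerate}
To see (b), note that at the midpoint of $I$ each $\vartheta_l$ performs an irrational rotation of $\R/\pi\mathbb{Z}$ as $j$ increases. Its equidistribution is uniform in the initial point. So for small $d$ and large $j_*$, each of the finitely many modes spoils only a small fraction of any $j_*$ consecutive stalls. This persists for nearby rotation angles.

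\subsection{The path of stalls}

We construct a path backward, in \emph{blocks}. A block starts from a $3d$-safe stall of type $i$ at a parameter $\theta$, with $k$ large. By (a), this stall remains $d$-safe for $|\theta'-\theta|\leq c/k$. We \emph{slide} it to a parameter $\theta'$ with
$$c/2k\leq|\theta'-\theta|\leq c/k,\qquad\omega_i(\theta')<\omega_i(\theta).$$
Put $C_0=(1000+4j_*)/\min_I\omega_1$. Only boundedly many stalls of either type lie within distance $C_0$ of ours in $u$. By (a), the set of $\theta'$ for which one of them is not $d_1$-safe has measure $O(d_1/k)$. So for a small fixed $d_1>0$, we can choose $\theta'$ such that all of them are $d_1$-safe.

Now choose a type $i'$. By (b), there is a $3d$-safe stall of type $i'$ at $\theta'$ which lies between $1000/\omega_1$ and $C_0$ below ours. We join the two by a chain of stalls of alternating types, with gaps in $[10,20]/\omega_1$. To do so, divide the distance into equal parts of length in $[14,16]/\omega_1$, their number having the appropriate parity, and take the nearest stall of the required type to each division point. The last stall starts the next block.

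Each block increases $k$ by an amount between two positive constants. It moves $\theta$ by an amount comparable to $1/k$, in a direction determined by the type. The two directions are opposite, by Lemma \ref{choice}(2). Let $I'$ be the middle half of $I$. We keep the type fixed until $\theta$ has crossed $I'$, and then change it. Since $\sum1/k=\infty$, the path crosses $I'$ infinitely many times.

\subsection{The time parametrization}

We run through this path forward, using a time parameter $\sigma\leq0$, and obtain functions $(\bar u,\bar w,\bar\theta)(\sigma)$. In each block put
$$K=\exp(k^{1/3}),\qquad T=\exp(k^{1/2}).$$
During a slide, $(\bar u,\bar w)$ is the spliced stall at $\bar\theta$. Let $\bar\ff$ be the right-hand side of (\ref{force}) at this stall. By (\ref{Lw}),
\begin{equation}\label{fbar}
\bar\ff=\omega_i\omega_i'\,\|\bar w/H\|^2/\|\Theta\|^2,\qquad c\,k\e^{11}\leq|\bar\ff|\leq Ck\e^{11}.
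\end{equation}
Thus $\bar\ff$ points in the forward direction of the slide. We let $\bar\theta'=\chi\bar\ff$, where $\chi$ is a cutoff function which vanishes outside the slides and equals $1$ except during the first and last unit of time of each slide.

Consecutive stalls of a chain are joined by the spliced transition of Proposition \ref{transition}. We cut it off, keeping $\bar u'\geq0$, so that it is constant outside an interval of length $2K$. Before and after each transition we rest at the stall for time $10T$. For $\sigma\geq0$ we rest at the final stall.

A block lasts for a time comparable to $k^{-2}\e^{-11}$, and $\chi\neq1$ only for a time $O(T)$. From now on $\e=e^{\bar u(\sigma)}$. Its largest value $\e(0)$ will be taken sufficiently small.

\section{Estimates for the linearized flow}

Divide $\R$ into \emph{windows} of length between $T$ and $2T$. On a window $W$ we put
$$\|h\|_{\sX}=\sum_{j\leq22,\ l\leq1}\|H^{j-1}\nabla^j\partial_\sigma^lh\|_{L^2(\OO\times W)},\qquad\|h\|_{\sY}=\sum_{j\leq20,\ l\leq1}\|H^{j+1}\nabla^j\partial_\sigma^lh\|_{L^2(\OO\times W)}.$$
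On $\V_0$ we use the weaker norms $\sX_0$ and $\sY_0$, obtained by inserting the factor $\e/H$. For $y=(\delta u,\delta w)$ and $f=(f_u,f_w)$ we put
$$\|y\|=\|\delta u\|_{H^1(W)}+\e^{-11/2}\|\delta w\|_{\sX},\qquad\|f\|_*=\|f_u\|_{L^2(W)}+\e^{-11/2}\|f_w\|_{\sY}.$$
The notation $A\lessapprox B$ means that $A\leq T^CB$ on every window. Note that $k^C\ll K$, $K^C\ll T$, and $T^C\ll\e^{-c}$ for all positive $c$ and $C$.

If the multiplet of $i$ contains other modes, then a stall can be rotated within it. To account for this, let $\Xi(\delta w)$ be the skew matrix acting on the two multiplets whose only nonzero entries are
$$\Xi_{li}=-\Xi_{il}=\e^{-11}\ip{\bar w_i}{\delta w_l},\qquad l\neq i\text{ in the multiplet of }i.$$
Let $\HH y=DG(\bar u,\bar w,\bar\theta)y-(0,\Xi(\delta w)\bar w)$, where $DG$ is the derivative in $(u,w)$. Let $\bar L_0$ and $\bar L_1$ be $L_0$ and $L_1$ evaluated at $(\bar u,\bar\theta)$.

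\begin{Proposition}\label{linear}
If $\omega_*$ is large enough, then each of the operators $\partial_\sigma-\bar L_0$, $\partial_\sigma-\bar L_1$, and $\partial_\sigma-\HH$ has a linear right inverse with the following property. For each fixed $a$, if the $\sY_0$, $\sY$, or $\|\cdot\|_*$ norm of the source is $\lessapprox\e^a$, then the $\sX_0$, $\sX$, or $\|\cdot\|$ norm of the solution is $\lessapprox\e^a$. These inverses are continuous on bounded sets with respect to weak convergence on each window.
\end{Proposition}

\begin{proof}
\emph{Step 1: reduction to two models.} By subtracting $((1+\partial_\sigma)^{-1}f_u,0)$ from the solution, we may assume that $f_u\in H^1$. We apply the interior parabolic $L^2$ estimates at scale $H$ to the equation and to its $\sigma$-derivative. They show that it suffices to bound the terms with $j=0$ in the norm of the solution.

Take any window together with its two neighbors. There the coefficients agree, up to $O(\e^{10})$, with those of a model on the whole line with $\theta$ fixed. The model is either a constant stall or a single transition. We shall construct right inverses $R_W$ for the models, of norm at most $K^C$ in the spaces based on $H^1(\R)$.

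Let $\chi_W$ be a partition of unity adapted to the windows, and let $\tilde\chi_W=1$ on the support of $\chi_W$, both with derivatives $O(1/T)$. Then $\sum\tilde\chi_WR_W\chi_W$ is a right inverse up to an operator of norm $O(K^C/T)$, which couples only nearby windows. The weights of nearby windows are comparable. So a Neumann series gives the required inverse, as well as the weak continuity.

\emph{Step 2: the operators $\bar L_0$ and $\bar L_1$.} For constant $u$, Proposition \ref{nonoscillating}(1) and Plancherel's theorem invert $\partial_\sigma-L_0$ on $L^2$, with an absolute bound. During a transition $u$ changes by at most $20/\omega_*$, so the operator remains invertible if $\omega_*$ is large.

For $\partial_\sigma-L_1$ we test with $Jv$. The time derivative drops out, since $J$ is symmetric and constant. So Proposition \ref{nonoscillating}(2) gives an estimate from $L^2(\R;\sE^*)$ to $L^2(\R;\sE)$, both for the operator and for its adjoint. In both cases, differentiating the equation gives the bound for $\partial_\sigma v$.

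\emph{Step 3: the operator $\HH$ at a stall.} After dividing $\delta w$ by $\sqrt{z_0}\,\e^{11/2}$, the operator is self-adjoint, of the form
$$\HH=\begin{pmatrix}d_0&b^*\\ b&L-\Pi\end{pmatrix}.$$
Here $d_0$ is a bounded number, and $b$ is a multiple of $(\partial_uL)\bar w$ which is bounded in $\sE^*$. On each of the other modes of the multiplet, $\Pi$ is a positive multiple of the projection onto $\bar w_i$.

By Lemma \ref{oscillating}(2), $(i\tau-L)^{-1}:\sE^*\to\sE$ has norm $O(k^2)$ for $|\tau|\geq1$. The Schur complement $i\tau-d_0-b^*(i\tau-L)^{-1}b$ has imaginary part at least $|\tau|$ in absolute value. So, if $\Pi$ is omitted, the resolvent has norm at most $k^C$ for $|\tau|\geq1$.

Next, $\HH^{-1}$ has $L^2$ norm at most $k^C$. On the modes $l\neq i$ this follows from Lemma \ref{oscillating}(3), from safety, and from the presence of $\Pi$. On the mode $i$, let $e$ be the unit eigenfunction with eigenvalue $O(\e)$. By Lemma \ref{oscillating}(1), $|\ip{b}{e}|\geq c$. Neglecting that eigenvalue, the $e$-component of the second row determines $\delta u$. The remainder of that row determines the part of $\delta w$ orthogonal to $e$, and the first row then determines $\ip{\delta w}{e}$.

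By self-adjointness, the $L^2$ bound holds for $(i\tau-\HH)^{-1}$ for all real $\tau$. Applying the resolvent identity twice, we conclude that $(i\tau-\HH)^{-1}$ has norm at most $k^C$ from $\R\oplus\sE^*$ to $\R\oplus\sE$ for all real $\tau$. Plancherel's theorem gives the inverse.

\emph{Step 4: the operator $\HH$ along a transition.} Let the transition take place in $|\sigma|\leq K$. It suffices to solve the equation up to an error less than half of the source. We treat three kinds of sources.

(i) \emph{Sources supported in $|\sigma|\geq4K$.} We apply the inverse at the corresponding stall, and cut off the solution in $K\leq|\sigma|\leq2K$. The solution satisfies the homogeneous equation for $|\sigma|<4K$. By nested cutoffs, its norm on $|\sigma|\leq2K$ is smaller than that of the source by any power of $k^C/K$. So the error is negligible.

(ii) \emph{Sources $(f_u,0)$.} We split $f_u$ at frequency $K^{C_1}$. For the high frequency part we take $\delta u$ to be its antiderivative, which leaves a relative error $k^CK^{-C_1}$. For the low frequency part we solve the linearized limit system by Proposition \ref{transition} and splice. This leaves a relative error $\e K^C$.

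(iii) \emph{Sources $(0,f_w)$ supported in $|\sigma|\leq5K$.} We first solve $(\partial_\sigma-L)w=f_w$ on $|\sigma|\leq7K$. For $\phi$ supported in $|\sigma|\leq8K$, Lemma \ref{oscillating}(1) and the inequality $\bar u'\geq0$ give, with norms over space-time,
\begin{align*}
\|(\partial_\sigma+L)\phi\|^2&=\|\partial_\sigma\phi\|^2+\|L\phi\|^2-\int\bar u'\ip{(\partial_uL)\phi}{\phi}\,d\sigma\\
&\geq\|\partial_\sigma\phi\|^2-C\e\|\phi\|^2\ \geq\ cK^{-2}\|\phi\|^2.
\end{align*}
By duality, $\partial_\sigma-L$ has a right inverse on $L^2$ of this interval, of norm $O(K)$.

To pass to $\sE^*$ and $\sE$, freeze $L$ on time intervals of length $k^{-C}$ and replace it by $L-2\cdot\mathbf{1}_{[-1,1]}(L)$. The resulting operators have inverses of norm $O(k^2)$, by Lemma \ref{oscillating}(2). Patching them reduces a source in $H^1(\sE^*)$ to a source in $H^1(L^2)$. It also gives the interior estimate
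$$\|w\|_{H^1(\sE)}\leq k^C\big(\|(\partial_\sigma-L)w\|_{H^1(\sE^*)}+\|w\|_{L^2}\big).$$
Hence we obtain $w$ with a loss of at most $K^C$.

On a mode $l\neq i$ in the multiplet of $i$, we add $\zeta(\sigma)\bar w_i$ to $w_l$, where
$$\zeta'+\e^{-11}\|\bar w_i\|^2\zeta=-\e^{-11}\ip{\bar w_i}{w_l},\qquad\zeta(-7K)=0.$$
By (\ref{splice}), this accounts for the term containing $\Xi$, up to a relative error $\e K^C$. Finally we cut off in $6K\leq|\sigma|\leq7K$. What remains is a source of type (i) and a source of type (ii), each larger than $f_w$ by at most a factor $K^C$. Choosing $C_1$ large completes the proof.
\end{proof}

\section{Non-uniqueness of the tangent flow at infinity}

\subsection{The equations}

We look for a metric and a positive function $N(\sigma)$ satisfying
\begin{equation}\label{deturck}
g=\bg_{u,\theta}+h,\qquad\partial_\sigma g=N\big(-2\Ric_g+20g+\mathcal{L}_{B(h)}g\big),
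\end{equation}
where $B$ is taken with respect to $\bg_{u,\theta}$. We write
$$u=\bar u+\delta u,\quad\theta=\bar\theta+\delta\theta,\quad h=v_0+v_1+Ow,\quad w=\bar w+\delta w,\quad y=(\delta u,\delta w).$$
Here $v_0\in\V_0$, $v_1\in\V_1^\perp$, and $O(\sigma)$ is the rotation of the multiplets given by $O'=O\,\Xi(\delta w)$ and $O(0)=1$. We shall arrange that $u'=N\mu(v_0)$ and $\theta'=N\ff$, with $\ff$ defined below. Under the identifications of Section 4.2, equation (\ref{deturck}) then becomes
$$h'+u'Z+\theta'\Theta=N(E_0+Lh+\N).$$
The term $\N$ consists of the terms at least quadratic in $h$, and of the terms $\mu(v_0)Z*h$ and $\ff\,O(h)$ produced by the identifications. Let $\N_0,\N_1,\N_w$ be its components in $\V_0,\V_1^\perp,\W$. It suffices to solve
\begin{align}
v_0'&=N(L_0v_0+E_0+\N_0),\label{eq0}\\
v_1'&=N(L_1v_1+\N_1),\label{eq1}\\
w'&=N(Lw+O^{-1}\N_w)-\Xi(\delta w)w,\label{eqw}\\
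\|Z\|^2u'&=N\big(\ip{E_0+\N}{Z}+\ip{v_0}{LZ}\big)-\ip{v_0'}{Z},\label{equ}\\
\theta'&=N\ff,\qquad\text{where}\quad\|\Theta\|^2\,\ff=\ip{\N}{\Theta}+\ip{v_1}{L\Theta}.\label{eqtheta}
\end{align}
Indeed, pairing (\ref{eq0}) with $Z$ shows that (\ref{equ}) is equivalent to $u'=N\mu(v_0)$. The quantity $\ff$ occurs in $\N$ linearly and with a small coefficient, so the last formula determines it.

We choose
\begin{equation}\label{lapse}
N=1-\chi+\chi\,\bar\ff/\ff.
\end{equation}
Then (\ref{eqtheta}) becomes $\delta\theta'=(1-\chi)\ff$. We impose this for $\sigma\leq0$, with $\delta\theta(-\infty)=0$, and keep $\delta\theta$ constant for $\sigma\geq0$. The other equations are imposed on all of $\R$.

Let $Q(w)$ be the quadratic part of $-2\Ric_{\bg+w}$, for $w\in\W$. Since $B(w)=0$, this is also the quadratic part of $\N$ in $w$.

\begin{Lemma}\label{quadratic}
For $w\in\W$ we have
\begin{align*}
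\ip{Q(w)}{Z}&=\tfrac12\ip{(\partial_uL)w}{w}+\textstyle\int Z*w*Lw+O(\e^2\|w\|_{\sE}^2),\\
\ip{Q(w)}{\Theta}&=\tfrac12\ip{(\partial_\theta L)w}{w}+O\big(\|w\|_{\sE}\|H\,Lw\|\big)+O(\e^2\|w\|_{\sE}^2).
\end{align*}
\end{Lemma}

\begin{proof}
Let $\mathcal{S}(g)=2\int(R-90)\,dg$ and $\mathcal{F}=-2\Ric+20g$. Then
$$D\mathcal{S}(g)[k]=\int\big(\ip{\mathcal{F}}{k}-\tfrac12\tr\mathcal{F}\,\tr k\big)\,dg.$$
Since $w$ is TT, the coefficient of $t^2$ in $\mathcal{S}(\bg+tw)$ is $\frac12\ip{Lw}{w}+\int E_0*w*w$. We differentiate this in $u$, and compare with the coefficient of $t^2$ in $D\mathcal{S}(\bg+tw)[Z]$. The latter is $\ip{Q(w)}{Z}$, plus terms containing $Lw$, $E_0$, or $\tr Z$. The dependence of the tensor $w$ on $u$ contributes another term $\int Z*w*Lw$. By Lemma \ref{errors} and $H^2\eta\leq\e^2$, the terms containing $E_0$ or $\tr Z$ are $O(\e^2\|w\|_{\sE}^2)$. The proof for $\Theta$ is the same.
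\end{proof}

\subsection{The flow on the orbifold}

\begin{Proposition}\label{existence}
If $\e(0)$ is small enough, then (\ref{eq0})--(\ref{lapse}) have a solution such that, on every window,
\begin{equation}\label{ball}
\|v_0\|_{\sX_0}+\|v_1\|_{\sX}\leq\e^{6.4},\qquad\|y\|\leq\e^{0.3},\qquad\|\delta\theta\|_{H^1}\leq\e^{10}.
\end{equation}
\end{Proposition}

\begin{proof}
Assume (\ref{ball}). We move all terms to the right-hand side except the operators of Proposition \ref{linear}, and estimate the result.

\emph{The nonlinear terms.} We have $\|w\|_{\sX}\lessapprox\e^{5.5}$ and $\|v_0/H^2\|\leq C\e^{5.4}$. By the Sobolev inequality at scale $H$,
\begin{equation}\label{pointwise}
|H^j\nabla^jw|\lessapprox\e,\qquad|H^j\nabla^jv_0|+|H^j\nabla^jv_1|\lessapprox\e^{1.9}\qquad(j\leq15),
\end{equation}
and $|\mu(v_0)|\lessapprox\e^{-0.1}$. These bounds hold in $H^1$ of time. Each nonlinear term is $H^{-2}$ times a product of factors $H^j\nabla^jh$ with $j\leq2$. Writing $\N=Q(Ow)+\N'$, we get
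$$\|Q(Ow)\|_{\sY}\lessapprox\e^{6.5},\qquad\|\N'\|_{\sY}\lessapprox\e^{7.4}.$$
Since $\|Z/H\|\leq C\e^{4.5}$, it follows that $\ip{\N'}{Z}\lessapprox\e^{11.9}$.

In $\ip{\N'}{\Theta}$, the terms quadratic in $v_0$ and the terms bilinear in $(v_0,w)$ do not contribute, because they lie in $\V_0$ and in $\W$. The term $\mu(v_0)Z*h$ contributes only through $v_1$. We estimate each remaining product by putting two factors in $\sX$. This gives $\ip{\N'}{\Theta}\lessapprox\e^{11.8}$. Also $\ip{v_1}{L\Theta}\lessapprox\e^{12.4}$.

\emph{The equation for $\theta$.} By Lemma \ref{quadratic}, $\|\ff\|_{H^1}\lessapprox\e^{11}$. During a slide we have $\|Lw\|_{\sY}\lessapprox\e^{5.8}$, by (\ref{splice}) and (\ref{ball}). So there $\|\ff-\bar\ff\|_{H^1}\lessapprox\e^{11.3}$. By (\ref{fbar}), $N$ is well defined and
$$\|N-1\|_{H^1}\lessapprox\e^{0.3}.$$
In each block $\chi\neq1$ only for a time $O(T)$, and $\e$ decreases geometrically from one block to the preceding one. Hence $\int_{-\infty}^\sigma(1-\chi)\ff$ has $H^1$ norm $\lessapprox\e^{11}$ on each window.

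\emph{The equations for $v_0$ and $v_1$.} Since $\|E_0\|\leq C\e^{5.5}$, we have $\|E_0\|_{\sY_0}\lessapprox\e^{6.5}$. The operators $L_0:\sX_0\to\sY_0$ and $L_1:\sX\to\sY$ are bounded, together with their derivatives in $u$ and $\theta$. So the terms $(NL_j-\bar L_j)v_j$ are $\lessapprox\e^{6.7}$, and both sources are $\lessapprox\e^{6.5}$.

\emph{The equations for $u$ and $w$.} Since $\|H^2\eta\|\leq C\e^6$, the terms $\ip{v_0}{LZ}$ and $\ip{v_0'}{Z}$ are $\lessapprox\e^{11.4}$ in $L^2$ of time. In the term $N\int Z*w*Lw$ from Lemma \ref{quadratic}, we replace $NLw$ by its value according to (\ref{eqw}). This gives an equivalent system. Since $H^2|Z|\leq C\e^2$, the new term is $\lessapprox\e^{12}$. By Lemma \ref{errors}, equations (\ref{eqw}) and (\ref{equ}) now read
$$(u,w)'=N\,G(u,w,\theta)-(0,\Xi(\delta w)w)+f,\qquad\|f\|_*\lessapprox\e^{0.4}.$$
By (\ref{splice}), $(\bar u,\bar w)$ solves (\ref{reduced}) up to an error $\lessapprox\e$. The terms quadratic in $y$ are $\lessapprox\e^{0.6}$. Where $N\neq1$, the reference solution is a stall, so $G\lessapprox\e^{0.3}$ and $(N-1)G\lessapprox\e^{0.6}$. Hence the source in the equation for $(\partial_\sigma-\HH)y$ is $\lessapprox\e^{0.4}$.

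Applying Proposition \ref{linear}, we obtain a map from the convex set (\ref{ball}) to itself. This set is compact with respect to weak convergence on each window. Such convergence implies locally uniform convergence of $u$, $\theta$, $O$, and of $h$ in $C^2$. So our map is continuous, and the Schauder-Tychonoff theorem provides a fixed point.
\end{proof}

Let $ds=N\,d\sigma$. By (\ref{pointwise}), equation (\ref{deturck}) is strictly parabolic, so $g$ is smooth in space. Pulling back by the flow of $-B(h)$, we obtain a smooth ancient solution of (\ref{NRF}) on $\OO$.

\subsection{The flow on the manifold}

Let $P=S^3\times S^3\times S^2\times X\to\OO$ be the circle orbibundle induced by the Seifert fibration $S^3\to S^2(p,q)$. Let $\mathsf{A}_0$ be the pullback of an invariant connection on that fibration. Our symmetries lift to $P$, with the reflections in $O(2)$ reversing the fibers. Consider the smooth metrics $g+e^{2\phi}(\mathsf{A}_0+\mathsf{a})^2$ on $P$, and let $\mathsf{F}=d(\mathsf{A}_0+\mathsf{a})$. Up to diffeomorphisms, (\ref{NRF}) is equivalent to the following system on $\OO$; see \cite{Lo10}:
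\begin{gather*}
\partial_sg=-2\Ric+20g+2\,d\phi\otimes d\phi+e^{2\phi}\mathsf{F}^2,\\
\partial_s\phi=\Delta\phi+10-\tfrac14e^{2\phi}|\mathsf{F}|^2,\qquad\partial_s\mathsf{a}=-d^*\mathsf{F}-dd^*\mathsf{a}+2\mathsf{F}(\nabla\phi,\cdot).
\end{gather*}
We add the Lie derivatives along $B(h)$ as before, and write
$$\phi=10s+\phi_0+\phi_1,\qquad s=-\e(0)^{-11}+\int_0^{\min(\sigma,0)}N,$$
where $\phi_0$ is constant in space and $\phi_1$ has mean zero. We add to (\ref{ball}) the conditions
$$\|\phi_0\|_{H^1}\leq1,\qquad\|\phi_1\|_{\sX}\leq\e^{100},\qquad\|\mathsf{a}\|_{\sX}\leq\e^{-1}.$$
Since $|s|\geq ck^{-2}\e^{-11}$, the terms containing $e^{2\phi}$ are smaller than any power of $\e$. So the new terms in the equation for $g$ do not affect the proof of Proposition \ref{existence}.

For $\bg$, the Laplacian on functions of mean zero and the Hodge Laplacian $\nabla^*\nabla+10+O(\eta)$ on $1$-forms are uniformly coercive on $\sE$. This follows from (\ref{hardy}) and the compactness argument of Proposition \ref{nonoscillating}(2). Hence Steps 1 and 2 of Proposition \ref{linear} apply to them, with $J=1$. The source for $\phi_1$ is $\lessapprox\e^{100.3}$. Since $|d\mathsf{A}_0|=O(H^{-2})$, the source for $\mathsf{a}$ is $\lessapprox\e^{-0.7}$. Finally $\phi_0$ is treated like $\delta\theta$, by integrating from $-\infty$, and this gives a bound $\lessapprox\e^{80}$.

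The same fixed point argument therefore yields an ancient solution of (\ref{NRF}) on $P$. Its fiber lengths tend to zero as $s\to-\infty$, and its quotient metric satisfies (\ref{ball}).

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{Thm_description}]
For both normalized flows, the diameter is bounded and $|{\Rm}|\leq C\e^{-2}$, by (\ref{pointwise}). Since $\e^{-11}\leq Ck^2|s|$, we obtain the stated bounds.

Fix a conjugate heat kernel measure. On $\OO$, let $\mathsf{K}$ be its density with respect to the volume measure $dv$. On $P$, we first average it over the circle action, and take $dv$ to be $e^{-10s}$ times the volume measure. In both cases $\partial_sdv=-(R-110)\,dv$, and
$$-\frac d{ds}\int\mathsf{K}^2dv=-2\int|\nabla\mathsf{K}|^2dv-\int(R-110)\mathsf{K}^2dv.$$
By Lemma \ref{errors} and (\ref{pointwise}), $H^2|R-110|\to0$ uniformly as $s\to-\infty$. The Hardy and Poincar\'e inequalities hold uniformly for all functions on $\OO$, and the total mass of $dv$ converges to some $V_\infty>0$. Hence the right-hand side is at most
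$$-c\Big(\int\mathsf{K}^2dv-V_\infty^{-1}\Big)+o(1)\int\mathsf{K}^2dv.$$
It follows that $\mathsf{K}\to V_\infty^{-1}$ in $L^2$ as $s\to-\infty$.

Let $\theta_0\in I'$. By Section 6.1, there are $s_j\to-\infty$ with $\theta(s_j)\to\theta_0$. Since $d\theta/ds\to0$, $\e\to0$, and $h\to0$ uniformly, the slices at time $s_j+s$ converge to $Y_{\theta_0}$ for every $s$, together with their measures. Lemma \ref{slices} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_main} and Theorem \ref{Thm_main_1}]
An isometry between two of the spaces $Y_\theta$ preserves the pair of vertices, so the two links are isometric. The spectrum of the link is discrete and contains $\lambda_1(\theta)$, which is strictly monotone on $I$. So each isometry class contains only finitely many $Y_\theta$. By Theorem \ref{Thm_description}, there are uncountably many non-isometric tangent flows at infinity.

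Finally, the Nash entropy of the flow on $\OO$ differs from $-\int\mathsf{K}\log\mathsf{K}\,dv$ by a quantity which converges as $s\to-\infty$. Since $\mathsf{K}$ converges in $L^2$, the Nash entropy is bounded.
\end{proof}

\appendix

\section{Proof of Proposition \ref{transition}}

Label the two modes by $-$ and $+$, according to the stall at which they are present. Let $\omega=\omega_1$, and put
$$t=\omega s,\qquad U=\omega(u-u_-),\qquad U_-=0,\qquad U_+=\Delta=\omega(u_+-u_-),\qquad\varrho_\pm=\omega_\pm/\omega.$$
After rescaling the amplitudes, (\ref{limit}) becomes
\begin{equation}\label{rescaled}
A_\pm=a_\pm e^{-i\varrho_\pm(U-U_\pm)},\qquad A_\pm=S_\pm(\omega\partial_t)\overline{A_\pm},\qquad U'=c_0-e^{-11U/\omega}(a_-^2+a_+^2).
\end{equation}
We solve this system for $\omega_*=\infty$ and then perturb. All estimates are uniform in $\Delta\in[10,20]$. We write $\alpha^*(\ell)=\overline{\alpha(\bar\ell)}$.

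\begin{Lemma}\label{multiplier}
For $S=S_\pm$ there is a bounded holomorphic function $\alpha$ on the strip $|\re\ell|\leq50$ such that $\alpha^*(\ell)=S(\omega\ell)\alpha(\ell)$. As $\omega_*\to\infty$, it converges uniformly to $\alpha_\infty=e^{-i\ell/2}\cos^{-50}(\ell/100)$.
\end{Lemma}

\begin{proof}
In (\ref{blaschke}), comparison with an integral gives $2\omega\sum\im z_j/|z_j|^2\to1$, while $\omega^2\sum|z_j|^{-2}\to0$. So $S(\omega\ell)\to e^{i\ell}$ locally uniformly. For $\im\lambda>0$, the squared modulus of the $j$-th factor is
$$1-4\im\lambda\,\im z_j/|\lambda-\bar z_j|^2.$$
Using only those $j$ comparable to $\max(\omega,|\lambda|^{1/2})$, we get $|S(\omega\ell)|\leq\exp(-c\min(\im\ell,\omega))$ for $|\re\ell|\leq60$ and $\im\ell\geq0$. Hence the convergence is uniform on this half-strip.

On the rectangle $|\re\ell|\leq60$, $|\im\ell|\leq2$, the function $\log(S(\omega\ell)e^{-i\ell})$ is small, and it changes sign under $*$. Let $\kappa$ be its Cauchy integral over the lower half of the boundary. Then $\kappa$ is uniformly small for $|\re\ell|\leq50$ and $\im\ell\geq-1$, and the logarithm equals $\kappa-\kappa^*$. We set $\alpha=\alpha_\infty e^{-\kappa}$ for $\im\ell\geq-1$, and $\alpha=\alpha^*S^*(\omega\,\cdot)$ for $\im\ell\leq1$. The two definitions agree on the overlap.
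\end{proof}

We may thus replace the middle equation of (\ref{rescaled}) by $\im(\alpha_\pm(\partial_t)A_\pm)=0$. For $\omega_*=\infty$, it says that $A_\pm$ is the restriction to $\im t=\frac12$ of a function holomorphic in $|\im t|<\frac12$ and real on $\R$. Such restrictions form an algebra. It contains $x-i\TT x$ for real $x$, where $\TT=-\tan(\partial_t/2)$. This allows us to take logarithms, as in Taubes' treatment of the vortex equations \cite{Ta80}.

The operator $\Lambda=\partial_t\TT$ has symbol $\tau\tanh(\tau/2)$. It is a Dirichlet-to-Neumann operator, so $(\Lambda+b)^{-1}$ has a positive kernel for each constant $b>0$. For $b=2c_0$, this kernel is asymptotic to a multiple of $e^{-\ell_0|t|}$, where $\ell_0\in(0,\pi)$ solves $\ell_0\tan(\ell_0/2)=2c_0$.

\begin{Lemma}\label{vortex}
For $\omega_*=\infty$ there is a smooth solution joining the two stalls, with $a_\pm>0$ and $U'>0$. As $|t|\to\infty$, $U'$ is asymptotic to a positive multiple of $e^{-\ell_0|t|}$.
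\end{Lemma}

\begin{proof}
Put
$$a_\pm=\sqrt{c_0}\,e^{-Y}(1+e^{\mp4\Delta t})^{-1/2},\qquad U=\TT\log a_-.$$
Since $\log a_+-\log a_-=2\Delta t$, we have $\TT\log a_+=U-\Delta$. So the middle equations hold. The last equation becomes
\begin{equation}\label{taubes}
\Lambda Y+c_0(1-e^{-2Y})=\Phi:=-\tfrac12\Lambda\log(1+e^{4\Delta t}).
\end{equation}
The multiplier $\tanh(\tau/2)/\tau$ has a positive kernel. Hence $\Phi$ is positive, even, and $O(e^{-\pi|t|})$.

The function $0$ is a subsolution. For small $\delta$, the function $\Phi_1(t)=\delta\Phi(\delta t)$ is at most $c_0/2$. Since $\Phi-\Phi_1$ is even and has integral zero, it equals $\Lambda Y_1$ for a bounded function $Y_1$. Then $Y_1+C$ is a supersolution for large $C$. Monotone iteration gives a bounded solution $Y>0$, which is smooth.

Since $c_0(1-e^{-2Y})\geq bY$ for some $b>0$, we have $Y\leq(\Lambda+b)^{-1}\Phi$, so $Y$ decays exponentially. In the identity
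$$(\Lambda+2c_0)Y=\Phi+c_0(e^{-2Y}-1+2Y),$$
the right-hand side is positive and is $O(e^{-\pi|t|}+Y^2)$. Iterating this, we get the asymptotics of $Y$, and hence of $U'=c_0(1-e^{-2Y})$.
\end{proof}

Fix $n=n_0+2$ and $\ell_1\in(\ell_0/2,\ell_0)$. Let $H^n_{b_-,b_+}$ be the space of functions lying in $e^{b_\pm t}H^n$ near $t=\pm\infty$. We take
$$\delta U\in H^{n+1}_{\ell_1,-\ell_1},\qquad\delta a_-\in H^n_{\ell_1,1-2\Delta},\qquad\delta a_+\in H^n_{2\Delta-1,-\ell_1}.$$
The three equations take values in the spaces $H^n$ with the same three pairs of weights.

\begin{Lemma}\label{surjective}
For $\omega_*=\infty$, the linearization at the above solution has a bounded right inverse between these spaces.
\end{Lemma}

\begin{proof}
We must solve
$$\im(\alpha_\infty(\partial_t)\delta A_\pm)=g_\pm,\qquad\delta U'+2\sum a_\pm\delta a_\pm=f,\qquad\text{where }\ \delta A_\pm=A_\pm\Big(\frac{\delta a_\pm}{a_\pm}-i\,\delta U\Big).$$
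Let $\pi_+(\ell)=\frac12(1+\operatorname{erf}(-i\ell))$. Then $\pi_++\pi_+^*=1$, and $\pi_+/\alpha_\infty$ is bounded on the strip. So $B_\pm=2i(\pi_+/\alpha_\infty)(\partial_t)g_\pm$ is a particular solution of the first equation.

The ratio $B_-/A_-$ lies in $H^n_{\ell_1,1}$, and $B_+/A_+$ lies in $H^n_{-1,-\ell_1}$. On these spaces $\TT$ is invertible. Let $d_\pm=\TT^{-1}\im(B_\pm/A_\pm)$, and put
$$\delta U=\TT x,\qquad\delta a_\pm=a_\pm\big(x+d_\pm+\re(B_\pm/A_\pm)\big).$$
Then $\delta A_\pm-B_\pm=A_\pm(1-i\TT)(x+d_\pm)$ belongs to the algebra above. So the first equation holds for every real $x$. The second equation becomes
$$\big(\Lambda+2c_0e^{-2Y}\big)x=f-2\sum a_\pm^2\big(d_\pm+\re(B_\pm/A_\pm)\big)\in H^n_{\ell_1,-\ell_1}.$$
The operator on the left is positive definite, and it differs from $\Lambda+2c_0$ by $O(e^{-\ell_0|t|})$. Hence there is a unique solution, and it lies in $H^{n+1}_{\ell_1,-\ell_1}$.
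\end{proof}

For finite $\omega_*$, we multiply $a_+$ by $e^{11\Delta/2\omega}$, so that both limits are exact stalls. By Lemma \ref{multiplier}, the error of this approximate solution and the change in its linearization both tend to zero in the above spaces as $\omega_*\to\infty$. Here we use that $\alpha(0)$ is real. Lemma \ref{surjective} and the implicit function theorem give a solution of (\ref{rescaled}), and its linearization still has a bounded right inverse.

Next we prove that $U'>0$. The deviation of $(U,a_+)$ from its limit at $+\infty$ satisfies the constant coefficient system obtained by linearizing at that stall. The remainder is bounded in $e^{-\ell_2t}H^n$, for a fixed $\ell_2\in(\ell_0,\min(2\ell_1,\pi))$. For $\omega_*=\infty$, the determinant of this system is a nonvanishing multiple of
$$\ell\sin(\ell/2)-2c_0\cos(\ell/2).$$
Its only zeros in $|\re\ell|\leq\ell_2$ are the simple zeros $\pm\ell_0$. By Lemma \ref{multiplier}, for large $\omega_*$ there are again exactly two zeros, which are real, simple, and close to $\pm\ell_0$. Shifting the contour of the Laplace transform, we find
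$$U'=Ce^{-\ell t}+O(e^{-\ell_2t})\qquad\text{as }t\to+\infty.$$
The remainder is uniform, and $(C,\ell)$ converges to its value in Lemma \ref{vortex}. So $U'>0$ for $t$ larger than a fixed constant. The same argument applies at $-\infty$. On the remaining compact interval, $U'>0$ by convergence.

Finally, let $f\in H^{n_0}(\R)$ be an unweighted source. The two constant coefficient systems have no zeros on the imaginary axis, so they can be solved in $H^{n_0}$. We cut off these two solutions near the corresponding ends and subtract them. The remaining source lies in the weighted spaces. There Lemma \ref{surjective} and the perturbation argument apply, with $n_0$ in place of $n$. This proves the proposition. \qed

\end{document}
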